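\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{te}{Theorem}[section]
\newtheorem{de}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CU}{\mathcal U}
\newcommand{\pr}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Horn}{Horn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\prf}{\noindent\emph{Proof:} }
\newcommand{\npa}[1]{\medskip\noindent{\bf #1}\quad}

\begin{document}
\title{\bf On $\beta$-addition of matrices at $\beta=3/2$}
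\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove the positive product formula for multivariate Bessel functions
of type $A_{n-1}$ with $\beta=3/2$, for all $n$ and all arguments. Thus
$\beta$-addition of spectra exists at this value, although no division
algebra corresponds to it. The representing measures come from complex
Hermitian matrices, weighted by the square of the theta function of a
spectral curve. The weight is verified by a residue identity for theta
functions of the second order.
\end{abstract}

\section*{Introduction}

Let $A$ and $B$ be independent self-adjoint $n\times n$ matrices with
given spectra $a$, $b$ and uniformly distributed eigenvectors. Over the
real, complex and quaternion numbers ($\beta=1,2,4$), the law
$\mu_{a,b}$ of the spectrum of $A+B$ is characterized by the product
formula
$$
 J(a,\xi)\,J(b,\xi)=\int J(c,\xi)\,d\mu_{a,b}(c)
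$$
for the multivariate Bessel function $J$. Dunkl theory defines $J$ for
all $\beta>0$. It is conjectured that the formula always holds with a
probability measure $\mu_{a,b}$. This is the type $A$ case of
R\"osler's conjecture \cite{R2}. In random matrix theory it is the
problem of the existence of $\beta$-addition \cite{GM}, \cite{BCG}.

For arbitrary $\beta$, positivity is classical when $n=2$, and when $B$
has rank one. R\"osler \cite{R2} proved it after averaging one argument
over a sphere. The limits $\beta\to\infty$ and $\beta\to0$ were studied
in \cite{GM} and \cite{BCG}. The conjecture is a scaling limit of
Stanley's positivity conjecture for products of Jack polynomials
\cite[Conjecture 8.3]{St}. A product formula in multiplicity one has
been announced by Safonkin \cite{Sa}, who also cites a Lean development
by Mickler on Stanley's conjectures; we have not examined the latter.
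We know of no published result which covers all $n$, $a$ and $b$ for a
value $\beta\notin\{1,2,4\}$.

Our main result, Theorem 1.1, does this for $\beta=3/2$. We do not
prove the conjecture for other values of $\beta$.

The proof constructs a matrix model. We fix $B$ and attach to a complex
Hermitian matrix $A$ the plane curve $\det(z-A-xB)=0$. The matrices with
a given curve fill a real torus in its Jacobian \cite{V}; such curves
were applied to Horn's problem by Speyer \cite{Sp}. The case $\beta=2$
corresponds to Haar measure on this torus, and the case $\beta=1$ to
its points of order two. We show that the case $\beta=3/2$ corresponds
to the square of the Riemann theta function.

Three ingredients come from mathematical physics. The coordinates of
\S2.3 are the flat coordinates of Whitham theory \cite{K}. The one-form
$\eta$ of \S2.4 is modelled on the variation of the genus one free
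energy \cite{EKK}. The kernel $N$ in Lemma 2.3 is the bosonized
correlator of three $\mathfrak{sl}_2$ currents at level one. We prove
the properties of these objects that we use.

Section 1 states the theorem and the two propositions on which it
rests. Section 2 describes the spectral curves and establishes the
residue identity. Section 3 deduces the theorem from the propositions,
which are proved in Section 4.

\section{The $3/2$-addition}

Let $n\ge2$ and $\mathsf C=\{a\in\R^n:a_1\ge\dots\ge a_n\}$. We identify
functions on $\mathsf C$ with symmetric functions on $\R^n$. Put
$$
 \Delta(a)=\prod_{i<j}(a_i-a_j),\qquad
 \sigma_i(a)=\sum_{j\ne i}\frac1{a_i-a_j},\qquad
 w=\Delta^{3/2},\qquad
 L=\sum_{i=1}^n\Big(\pr_i^2+\frac32\,\sigma_i\pr_i\Big).
$$
Let $J(a,\xi)$ be the $S_n$-average of the Dunkl kernel of type
$A_{n-1}$ with multiplicity $\beta/2=3/4$.

We use the following standard facts \cite{dJ}, \cite{R1}. The function
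$J$ is entire, $J(0,\xi)=J(a,0)=1$, and $|J(a,i\xi)|\le1$ for real
$a,\xi$. For a suitable $\gamma>0$ the transform
$$
 \mathcal F\psi(\xi)=\hat\psi(\xi)
 =\gamma\int_{\mathsf C}\psi(a)J(a,-i\xi)\,w(a)\,da
$$
is unitary on $L^2(\mathsf C,w)$, and its inverse has kernel
$\gamma J(a,i\xi)$. It is an automorphism of the space of symmetric
Schwartz functions, and it turns $L$ into multiplication by $-|\xi|^2$.
In particular, symmetric $C_c^\infty$ functions form a core for $L$.
Finally, for $s>0$,
\begin{equation}\label{schr}
 e^{isL}\psi(a)=\mathrm{const}(s)\;e^{i|a|^2/4s}\,
 \mathcal F\big(e^{i|\cdot|^2/4s}\psi\big)(a/2s).
\end{equation}

\begin{de}
The translate of a symmetric Schwartz function $\psi$ by
$b\in\mathsf C$ is
$$
 T_b\psi(a)=\gamma\int_{\mathsf C}\hat\psi(\xi)\,
 J(a,i\xi)\,J(b,i\xi)\,w(\xi)\,d\xi .
$$
\end{de}

\subsection{The product formula}

Let $\Horn(a,b)\subset\mathsf C$ be the set of spectra of sums of two
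complex Hermitian matrices with spectra $a$ and $b$.

\begin{te}
Let $\beta=3/2$. For every $n$ and all $a,b\in\mathsf C$ there is a
probability measure $\mu_{a,b}$ on $\Horn(a,b)$ such that
\begin{equation}\label{prod}
 J(a,\xi)\,J(b,\xi)=\int J(c,\xi)\,d\mu_{a,b}(c),
 \qquad \xi\in\C^n .
\end{equation}
\end{te}
\prf See Section 3. $\Box$

\subsection{A weight on Hermitian matrices}

Fix $B=\mathrm{diag}(b)$ with $b_1>\dots>b_n$. Let $\CH$ be the space
of complex Hermitian matrices, with the Hilbert--Schmidt norm and
Lebesgue measure $dA$. For $A\in\CH$ put
$$
 F_A(x,z)=\det(z-A-xB).
$$
This polynomial lies in the real affine space $\CP$ of polynomials
$\prod_i(z-b_ix)+(\text{terms of degree}<n)$, which has dimension
$n(n+1)/2$. The map $A\mapsto F_A$ is proper.

The leading form is square-free. Hence each $F\in\CP$ has $(n-1)^2$
critical points $p\in\C^2$, counted with multiplicity, and they stay
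bounded when $F$ does. The discriminant
$$
 D(F)=\prod_pF(p)
$$
is a real polynomial on $\CP$. It vanishes exactly when the projective
curve $F=0$ is singular. Let $\CH^\circ=\{A:D(F_A)\ne0\}$, and let
$\CU$ be its image in $\CP$. The set $\CH^\circ$ has full measure,
since a general plane curve is determinantal and $\CH$ is Zariski dense
in the space of complex matrices. The set $\CU$ is open by Lemma 2.1
below.

Let $A\in\CH^\circ$ and $t\in\R$. The matrix $A+tB$ has simple
spectrum, since a multiple eigenvalue would give a singular point of
the curve. Denote this spectrum by $a(t)\in\mathsf C$, and the spectral
projections by $\Pi_i(t)$. Then $a(t)$ is a smooth function on $\CU$,
and $\Pi_i(t)$ is the gradient of $a_i(t)$ on $\CH^\circ$. We regard
$\Pi_i(t)$ as a vector field, and functions on $\CU$ as functions on
$\CH^\circ$.

\begin{prop}
There is a positive smooth function $R$ on $\CH^\circ$, which belongs
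to $L^2_{\rm loc}(\CH)$, such that
\begin{equation}\label{ibp}
 \int_{\CH}\Big(\langle\Pi_i(t),\nabla h\rangle
 +\frac32\,\sigma_i(a(t))\,h\Big)R\,dA=0
\end{equation}
for all $t\in\R$, all $i$, and all $h\in C_c^\infty(\CU)$.
\end{prop}

The function $R$ is given by \eqref{weight}. The identity \eqref{ibp}
is asserted only for functions of the curve. To remove the condition on
the support we therefore need cutoffs which also depend only on the
curve.

\begin{prop}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to
$0$ on $[2,\infty)$. Put $\chi_\ell=\chi(-\ell^{-1}\log|D(F_A)|)$. Then
$\nabla\chi_\ell\to0$ in $L^2_{\rm loc}(\CH)$ as $\ell\to\infty$.
\end{prop}
\prf Both propositions are proved in Section 4. $\Box$

\begin{cor}
For almost every $a$, the measure $\mu_{a,b}$ is the conditional law of
the spectrum of $A+B$ under $R\,dA$, given that $A$ has spectrum $a$.
\end{cor}
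\prf This is the identity $T=T_b$ of \S3.3. $\Box$

\section{Spectral curves and theta functions}

\npa{2.1} Let $F=F_A\in\CU$, and let $C$ be the smooth projective curve
$F=0$. Its genus is $g=(n-1)(n-2)/2$. The map $x:C\to\mathbb P^1$ has
degree $n$ and is unramified over $\R\cup\{\infty\}$. For a tangent
vector $\delta F$ we write $\delta z=-\delta F/F_z$ for the variation
of $z$ at fixed $x$.

The matrix $M=z-A-xB$ gives an exact sequence
$0\to\CO(-1)^n\to\CO^n\to\CL\to0$ on $\mathbb P^2$, where $\CL$ is a
line bundle on $C$. Let $\CL'$ be defined in the same way by the
transpose of $M$. The bundles $\CL(-1)$ and $\CL'(-1)$ have degree
$g-1$ and no cohomology. Moreover $\CL\otimes\CL'=\CO_C(n-1)$, and the
products of their generating sections are the entries of $\adj M$
\cite{V}.

\begin{lem}
The map $A\mapsto F_A$ is a submersion on $\CH^\circ$. On real symmetric
matrices in $\CH^\circ$ it is a local diffeomorphism.
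\end{lem}
\prf The differential is $\delta A\mapsto-\tr(\adj M\,\delta A)$. The
kernel of $(\CL')^n\to\CL\otimes\CL'$ is a quotient of $\CL'(-1)^n$, so
its $H^1$ vanishes. Hence the entries of $\adj M$ span the polynomials
of degree less than $n$. If $A$ is symmetric, so is $\adj M$, and
symmetric $\delta A$ suffice. In that case the dimensions agree. $\Box$

\npa{2.2} We recall two known results on the fibre over $F\in\CU$.
\begin{itemize}
\item[(a)] The map $A\mapsto\CL(-1)$ identifies the fibre, modulo
conjugation by diagonal unitary matrices, with a real $g$-dimensional
torus in $\mathrm{Pic}^{g-1}(C)$. This torus is a component of the set
$\{\xi:\xi+\bar\xi=K_C\}$. See \cite{V} and \cite{HV}.
\item[(b)] The coefficients of $F_A$ commute under the Lie--Poisson
bracket. Their flows act on $\CL$ by translations \cite{RS}.
\end{itemize}

Choose a symplectic basis $\mathsf a_j,\mathsf b_j$ of $H_1(C,\Z)$ in
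which the $\mathsf a_j$ span the cycles reversed by complex
conjugation. Let $\omega=(\omega_1,\dots,\omega_g)$ be the normalized
differentials and $\tau$ the period matrix. Put
$$
 \theta(u)=\sum_{m\in\Z^g}c_m\,e^{2\pi i\,m\cdot u},\qquad
 \Theta(u)=\sum_{m\in\Z^g}c_m^2\,e^{4\pi i\,m\cdot u},\qquad
 c_m=e^{\pi i\,m\cdot\tau m}.
$$
For $g=0$ both functions equal $1$.

Subtracting the Riemann constant from $\CL(-1)$ gives a point $e=e(A)$
of the Jacobian with $\theta(e)\ne0$. Transposition of $A$ sends $e$ to
$-e$. Thus the torus in (a) is the translate of $\R^g/\Z^g$ by a half
period. Every such translate other than $\R^g/\Z^g$ contains an odd
half period, where $\theta$ vanishes. So the torus is $\R^g/\Z^g$.

Let $\mathsf K=\frac12\Z^g/\Z^g$. Each $\kappa\in\mathsf K$ is
represented by a real symmetric matrix, unique up to conjugation by
diagonal signs. Indeed, if $A^{\top}=dAd^{-1}$ with $d$ diagonal and
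unitary, then $d^{1/2}Ad^{-1/2}$ is symmetric and Hermitian.

The flows in (b) preserve $dA$. By Lemma 2.1 and Liouville's theorem
they act transitively on each fibre. Hence, given $F$, the point $e$ is
uniformly distributed under $dA$.

We also need an upper bound for $\theta$. The real locus
$C(\R)=x^{-1}(\R\mathbb P^1)$ divides $C$. So the intersection number
of any cycle with its conjugate is even, and $2\re\tau$ is an integer
matrix with even diagonal. Thus $c_m$ is real, and its sign depends
only on $m$ modulo $2$. On $\R^g/\Z^g$ the function $\theta$ is
therefore real, and it is positive because it has no zeros and has mean
$1$. The sum of the $c_m$ over one class modulo $2$ is a signed average
of the values $\theta(\kappa)$. Consequently
\begin{equation}\label{thetabound}
 0<\theta(e)\le\sum_m|c_m|\le2^g\max_{\kappa\in\mathsf K}\theta(\kappa).
\end{equation}

Let $E(P,Q)$ be the prime form and $W(P,Q)=d_Pd_Q\log E(P,Q)$ the
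normalized bidifferential. Let $\Pi(P)=\adj M/F_z$ be the spectral
projection at $P\in C$. Then
\begin{equation}\label{szego}
 \frac{\tr\big(\Pi(P)\Pi(Q)\big)}{(x_P-x_Q)^2}\,dx_P\,dx_Q
 =W(P,Q)+\sum_{j,k}\pr_j\pr_k\log\theta(e)\,\omega_j(P)\,\omega_k(Q).
\end{equation}
To see this, pair a right eigenvector at $P$ with a left eigenvector at
$Q$, and divide by $x_P-x_Q$. The result has a pole only on the
diagonal, so it is the Szeg\H o kernel of $\pm e$. The left side of
\eqref{szego} is the product of these two kernels, and the formula is
\cite[Corollary 2.12]{F1}.

The bidifferential $W$ depends only on the span of the $\mathsf a_j$.
Formula \eqref{szego} and the mean value $1$ determine the function
$\theta(e(A))$ on the fibre. This function is therefore independent of
the choice of basis.

\npa{2.3} Fix $t\in\R$ and $i$. Write $a=a(t)$,
$\sigma=\sigma_i(a)$ and $Q=(t,a_i)\in C$. Differentials at $Q$ are
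evaluated in the coordinate $x$, and we put $v=\omega(Q)\in\C^g$.
Consider the functions
$$
 a_1,\dots,a_n;\qquad
 \dot a_j=\frac{da_j}{dt}\quad(j<n);\qquad
 s_j=\oint_{\mathsf a_j}\lambda\quad(j\le g),\qquad
 \text{where}\quad\lambda=\frac{z\,dx}{(x-t)^2}.
$$
The sum of all $n$ slopes $\dot a_j$ is the constant $\tr B$.

Write $\delta F=F_0(z)+(x-t)F_1(z)+(x-t)^2\phi(x,z)$, with degrees at
most $n-1$, $n-2$ and $n-3$. The Jacobian matrix of $(a,\dot a,s)$ with
respect to $(F_0,F_1,\phi)$ is block triangular. Up to sign, its
diagonal blocks have determinants $\Delta(a)^{-1}$, $\Delta(a)^{-1}$
and $\det\big(\oint_{\mathsf a_j}\phi_k\,dx/F_z\big)$, where $\phi_k$
runs over the monomials of degree at most $n-3$. Hence $(a,\dot a,s)$
are local coordinates on the complexification of $\CU$, and the measure
$$
 \nu'=\Delta(a)^2\,|da\,d\dot a\,ds|
$$
does not depend on $t$. Comparing poles and $\mathsf a$-periods, we find
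\begin{equation}\label{flat}
 \pr_{a_i}\lambda=W(\cdot,Q),\qquad \pr_{s_j}\lambda=\omega_j .
\end{equation}

A \emph{second order theta function} is an entire $\Z^g$-periodic
function $f$ with
$f(u+\tau m)=e^{-2\pi i\,m\cdot\tau m-4\pi i\,m\cdot u}f(u)$ for
$m\in\Z^g$. Such a function is even. Let $f_0$, $f_2$, $f_4$ denote its
value and its second and fourth derivative tensors at $0$. Define the
tangent vector
$$
 X_f=f_0\,\pr_{a_i}+\frac12\sum_{j,k}(f_2)_{jk}\,v_k\,\pr_{s_j}.
$$
The field $\Pi_i(t)$ induces the variation
$\delta z(P)=\tr(\Pi(P)\Pi(Q))$. So by \eqref{szego} and \eqref{flat}
its image $X^e$ in the tangent space of $\CU$ is
$$
 X^e=\pr_{a_i}+\sum_{j,k}\pr_j\pr_k\log\theta(e)\,v_k\,\pr_{s_j}.
$$
Equivalently, $\theta(e)^2X^e=X_f$ for
$f(u)=\theta(e+u)\theta(e-u)$. It follows that
\begin{equation}\label{avg}
 \int X^e\,de=\pr_{a_i},\qquad
 \int\theta(e)^2X^e\,de=X_\Theta,\qquad
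 \theta(\kappa)^4X^\kappa=X_{f^\kappa},
\end{equation}
where the integrals are over $\R^g/\Z^g$, and
$f^\kappa(u)=\theta(\kappa)^2\theta(\kappa+u)^2$ for
$\kappa\in\mathsf K$.

\begin{lem}
As $t$ and $i$ vary, the vectors $\pr_{a_i}$ span the tangent space of
$\CU$. So do the vectors $X^\kappa$, for each $\kappa\in\mathsf K$. The
image $\nu$ of $dA$ on $\CU$ is locally a constant multiple of $\nu'$.
\end{lem}
\prf By Lemma 2.1, the metric at $A$ induces a positive definite form
$G_e$ on the cotangent space of $\CU$, and $X^e=G_e(da_i(t),\cdot)$.
The covectors $da_i(t)$ span, because a polynomial of degree less than
$n$ which vanishes on $C(\R)$ is zero. Applying $\int G_e\,de$ and
$G_\kappa$ to them gives the first two claims.

By Weyl's integration formula, $\Pi_i(t)$ has divergence $2\sigma$ on
$\CH$. By \eqref{avg} this gives $\dv_\nu\pr_{a_i}=2\sigma$. Clearly
$\dv_{\nu'}\pr_{a_i}=2\sigma$ as well. Thus all the fields $\pr_{a_i}$
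annihilate $d\nu/d\nu'$. $\Box$

\npa{2.4} Assume in this paragraph that $x:C\to\mathbb P^1$ has $n(n-1)$
ramification points $r$ with distinct values $x_r$. This is a Zariski
open condition. It holds for a general small smoothing of $n$ general
lines with slopes $b_j$, so it holds on a dense open subset of $\CU$.

Near $r$ we use the coordinate $\zeta$ with $x=x_r+\zeta^2/2$.
Differentials at $r$ are evaluated in this coordinate, and primes
denote $\zeta$-derivatives at $0$. Define $S_r$ by the expansion
\cite{F1}
$$
 E(\zeta,-\zeta)^{-2}=\frac1{4\zeta^2}+\frac{S_r}6+O(\zeta^2).
$$
For a tangent vector $\delta$ write $\delta z\,dx=\Psi(\zeta)\,d\zeta$
near $r$. Then $\delta x_r=-\Psi(0)/z'$. Define a one-form by
\begin{equation}\label{eta}
 \eta(\delta)=-\frac1{48}\sum_r\frac1{z'}
 \Big(\Psi''+\Big(4S_r-\frac{z'''}{z'}\Big)\Psi(0)\Big).
\end{equation}
It does not depend on $t$ or $i$.

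Put $\rho_r=-(x_r-t)^2/z'$. For a second order theta function $f$ put
$$
 Y_r(f)=\frac14\,f_2(\omega,\omega)\,W(r,Q)
 +\frac1{24}\,f_4(\omega,\omega,\omega,v),\qquad
 Y(f)=\sum_r\rho_r\,Y_r(f),
$$
where $\omega=\omega(r)$. The following identity eliminates the fourth
derivatives of $f$. It is the main step of the paper.

\begin{lem}
Every second order theta function satisfies
\begin{equation}\label{key}
 Y(f)=-\eta(X_f)-\frac{\sigma}6\,f_0 .
\end{equation}
\end{lem}
\prf For $P,P'\in C$ let $u=\int_{P'}^P\omega$, and put
$$
 N(P,P')=\frac{\pr_vf(u)+2f(u)\int_{P'}^PW(\cdot,Q)}{E(P,P')^2},
$$
with both integrals taken along the same path. Let $P$ go around
$\mathsf b_j$. Then $f(u)$ and $E^2$ acquire the same factor. Apart from
this factor, $\pr_vf$ changes by $-4\pi iv_jf$, and the integral of $W$
changes by $2\pi iv_j$. These changes cancel. Nothing changes around
$\mathsf a_j$. Thus $N$ is a single-valued antisymmetric bidifferential.
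It has at most simple poles, along $P=P'$, $P=Q$ and $P'=Q$.

Let $P_1,\dots,P_n$ be the points over $x$. Consider the rational
differential
$$
 \Xi=(x-t)^2\sum_{j\ne k}\frac1{z(P_j)-z(P_k)}\,
 \frac{N(P_j,P_k)}{dx(P_j)\,dx(P_k)}\;dx .
$$
It is regular at $x=t$, and it is $O(x^{-3})\,dx$ at infinity. Since
$C$ is a smooth plane curve, $z(P_j)=z(P_k)$ only at ramification
points. So all poles of $\Xi$ are among the $x_r$. Near $x_r$, the terms
which involve exactly one ramified sheet add up to traces of
holomorphic differentials, and these are regular. Only the pair of
ramified sheets, $P=\zeta$ and $P'=-\zeta$, contributes to the residue.

Let $\Omega=f_0W(\cdot,Q)+\frac12f_2(\omega(\cdot),v)$ be the variation
of $\lambda$ along $X_f$. We have
$u=2\zeta\omega+\frac13\zeta^3\omega''+O(\zeta^5)$, and the integral of
$W$ has an expansion of the same form. Hence the numerator of $N$
equals
$$
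 4\zeta\Big(\Omega(0)+\zeta^2\Big(\frac{\Omega''}6+8Y_r(f)\Big)
 +O(\zeta^4)\Big).
$$
Also $z(\zeta)-z(-\zeta)=2z'\zeta+\frac13z'''\zeta^3+O(\zeta^5)$.
Therefore
$$
 \operatorname*{Res}_{x_r}\Xi=\frac{\rho_r}2\Big(8Y_r(f)
 +\frac{\Omega''}6
 +\Big(\frac{2S_r}3-\frac{z'''}{6z'}+\frac1{x_r-t}\Big)\Omega(0)\Big).
$$

For $\delta=X_f$ we have $\Psi=(x-t)^2\Omega$. Thus
$\Psi''=(x_r-t)^2\Omega''+2(x_r-t)\Omega(0)$ and
$\delta x_r=\rho_r\Omega(0)$. The residue theorem now reads
$$
 8Y(f)+8\eta(X_f)+\frac23\sum_r\frac{\delta x_r}{x_r-t}=0 .
$$
Finally, $\Delta(a)^2=\Delta(b)^2\prod_r(t-x_r)$. So the last sum
equals $X_f\log\Delta(a)^2=2\sigma f_0$. $\Box$

\begin{lem}
For $\kappa\in\mathsf K$ one has
\begin{equation}\label{divs}
 \dv_\nu X_\Theta=-3\,\eta(X_\Theta)+\frac32\,\sigma\,\Theta(0),
 \qquad
 \dv_\nu X_{f^\kappa}=-6\,\eta(X_{f^\kappa})+\sigma\,\theta(\kappa)^4 .
\end{equation}
\end{lem}
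\prf In our normalization, Rauch's formulas \cite{F2} are
$$
 \delta v_k=\sum_r\delta x_r\,\omega_k(r)\,W(r,Q),\qquad
 \delta\tau_{jk}=2\pi i\sum_r\delta x_r\,\omega_j(r)\,\omega_k(r).
$$
By \eqref{flat}, $\pr_{a_i}x_r=\rho_rW(r,Q)$ and
$\pr_{s_j}x_r=\rho_r\omega_j(r)$. Let $\pr_r$ denote differentiation in
$x_r$ through $\tau$, at fixed $u$. The series for $\theta$ and $\Theta$
give
$$
 \pr_r\theta=\frac12\,\pr_\omega^2\theta,\qquad
 \pr_r\Theta=\frac14\,\pr_\omega^2\Theta,\qquad\omega=\omega(r).
$$
Computing in the coordinates $(a,\dot a,s)$ and using Lemma 2.2, we get
$$
 \dv_\nu X_f=2\sigma f_0+\sum_r\rho_r\Big[
 \Big(\pr_rf_0+\frac12f_2(\omega,\omega)\Big)W(r,Q)
 +\frac12(\pr_rf_2)(\omega,v)\Big].
$$
For $f=\Theta$ the bracket is
$\frac34f_2(\omega,\omega)W(r,Q)+\frac18f_4(\omega,\omega,\omega,v)
=3Y_r(f)$.

For $f=f^\kappa$ put $\vartheta(u)=\theta(\kappa+u)$, an even function.
Then $f_0=\vartheta_0^4$, $f_2=2\vartheta_0^3\vartheta_2$, and
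$$
 f_4(\omega,\omega,\omega,v)
 =2\vartheta_0^3\,\vartheta_4(\omega,\omega,\omega,v)
 +6\vartheta_0^2\,\vartheta_2(\omega,\omega)\,\vartheta_2(\omega,v).
$$
The bracket becomes
$$
 3\vartheta_0^3\,\vartheta_2(\omega,\omega)\,W(r,Q)
 +\frac32\vartheta_0^2\,\vartheta_2(\omega,\omega)\,\vartheta_2(\omega,v)
 +\frac12\vartheta_0^3\,\vartheta_4(\omega,\omega,\omega,v)=6Y_r(f).
$$
Substituting \eqref{key} gives both formulas. $\Box$

\section{Proof of Theorem 1.1}

\npa{3.1} Suppose first that $b$ has distinct entries. Let $\mathsf m$
be the image of $R\,dA$ under the map $A\mapsto(a,c)=(a(0),a(1))$. It is
a positive Radon measure on $\mathsf C\times\mathsf C$. On its support
$c\in\Horn(a,b)$, so the Hoffman--Wielandt inequality gives
\begin{equation}\label{HW}
 |c-a|\le|b|,\qquad |c-b|\le|a| .
\end{equation}
Since $R\in L^2_{\rm loc}$, Proposition 1.2 shows that
$\int_KR\,|\nabla\chi_\ell|\,dA\to0$ for every compact $K\subset\CH$.

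Take $h=\chi_\ell\,\varphi(a(t))$ in \eqref{ibp}, where $\varphi$ is
smooth with compact support in the interior of $\mathsf C$. Letting
$\ell\to\infty$, we obtain
$$
 \int\Big(\pr_i\varphi+\frac32\sigma_i\varphi\Big)(a(t))\,R\,dA=0,
 \qquad i=1,\dots,n.
$$
The walls of $\mathsf C$ carry no mass. Hence both marginals of
$\mathsf m$ are positive multiples of $w\,da$. The conditional
expectation $T\psi(a)=\mathbb E_{\mathsf m}[\psi(c)\,|\,a]$ is therefore
a bounded, positivity preserving operator on $L^2(\mathsf C,w)$.

Now let $\varphi,\psi$ be symmetric $C_c^\infty$ functions. Take
$h=\chi_\ell\,\pr_i\varphi(a)\,\psi(c)$ in \eqref{ibp} with $t=0$, sum
over $i$, and let $\ell\to\infty$. This gives
$$
 \int L\varphi(a)\,\psi(c)\,d\mathsf m
 =-\int_{\CH}\big\langle\nabla[\varphi(a)],\nabla[\psi(c)]\big\rangle
 \,R\,dA .
$$
The same argument with $t=1$ shows that the right side equals
$\int\varphi(a)\,L\psi(c)\,d\mathsf m$. Since these functions form a
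core, $T$ commutes with the self-adjoint operator $L$, and so with
$e^{isL}$.

\npa{3.2} We show that $T$ is a multiplier for $\mathcal F$, by the
usual asymptotic velocity argument of scattering theory. Let $q$ be a
bounded Lipschitz function on $\mathsf C$, and let $q_s$ be
multiplication by $q(a/2s)$. By \eqref{HW} and the positivity of $T$,
$$
 \|[T,q_s]\|\le\|T\|\,\mathrm{Lip}(q)\,|b|/2s .
$$
By \eqref{schr},
$$
 e^{-isL}q_s\,e^{isL}
 =e^{-i|a|^2/4s}\,\mathcal F^{-1}q\,\mathcal F\,e^{i|a|^2/4s},
$$
which tends strongly to $\mathcal F^{-1}q\,\mathcal F$ as $s\to\infty$.
Thus $\mathcal FT\mathcal F^{-1}$ commutes with multiplication by every
such $q$. It is therefore multiplication by a bounded function
$k(\xi)$.

\npa{3.3} For a symmetric $\psi\in C_c^\infty$, the function $T\psi$
consequently has the continuous version
$\gamma\int k(\xi)\hat\psi(\xi)J(a,i\xi)\,w\,d\xi$. By the second
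inequality in \eqref{HW}, its value at $a=0$ is $\psi(b)$. Hence
$$
 \int k(\xi)\,\hat\psi(\xi)\,w\,d\xi
 =\int J(b,i\xi)\,\hat\psi(\xi)\,w\,d\xi .
$$
The functions $\hat\psi$ are dense among symmetric Schwartz functions.
So $k(\xi)=J(b,i\xi)$ almost everywhere, that is, $T=T_b$.

The value $T_b\psi(a)$ is continuous in $(a,b)$. It follows that for
all $a,b\in\mathsf C$ the functional $\psi\mapsto T_b\psi(a)$ is
positive. It vanishes when $\psi$ vanishes near $\Horn(a,b)$, because
this set depends continuously on $(a,b)$. So the functional is given by
a positive measure $\mu_{a,b}$ on $\Horn(a,b)$. Inserting the inversion
formula for $\psi$ in $T_b\psi(a)=\int\psi\,d\mu_{a,b}$ yields
\eqref{prod} for imaginary $\xi$. By analyticity it holds for all
$\xi$. At $\xi=0$ it says that $\mu_{a,b}$ has mass $1$. $\Box$

\section{Proof of Propositions 1.1 and 1.2}

\npa{4.1} We first construct $R$. By Lemma 2.1, each
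$\kappa\in\mathsf K$ gives a local inverse of the map $A\mapsto F_A$ on
real symmetric matrices. Let $\nu_\kappa$ be the image of Lebesgue
measure on this branch. Define smooth positive functions
$\Lambda_\kappa$, locally on $\CU$, by
$$
 \nu_\kappa=\Lambda_\kappa\,\theta(\kappa)^4\,\nu .
$$
On real symmetric matrices the field $\Pi_i(t)$ has divergence
$\sigma$. By \eqref{avg} this means that
$$
 \dv_\nu(\Lambda_\kappa X_{f^\kappa})
 =\sigma\,\Lambda_\kappa\,\theta(\kappa)^4 .
$$
Comparison with the second formula of \eqref{divs} gives
$X^\kappa\log\Lambda_\kappa=6\,\eta(X^\kappa)$. This holds for all $t$
and $i$, and $\eta$ depends on neither. So Lemma 2.2 implies
\begin{equation}\label{dLambda}
 d\log\Lambda_\kappa=6\,\eta
\end{equation}
on the dense open set of \S2.4. By continuity, the ratios of the
$\Lambda_\kappa$ are locally constant on all of $\CU$. Therefore
$\Lambda=\min_\kappa\Lambda_\kappa$ is a globally defined smooth
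positive function on $\CU$, and it also satisfies \eqref{dLambda}. We
define
\begin{equation}\label{weight}
 R(A)=\theta(e(A))^2\,\Lambda(F_A)^{1/2}.
\end{equation}

By \eqref{dLambda} and the first formula of \eqref{divs},
$$
 \dv_\nu\big(\Lambda^{1/2}X_\Theta\big)
 =\frac32\,\sigma\,\Lambda^{1/2}\,\Theta(0).
$$
Both sides are continuous, so this holds throughout $\CU$. Integrating
over the fibres and using \eqref{avg}, we rewrite the left side of
\eqref{ibp} as
$$
 \int_{\CU}\Big(X_\Theta h+\frac32\,\sigma\,\Theta(0)\,h\Big)
 \Lambda^{1/2}\,d\nu
 =\int_{\CU}\dv_\nu\big(h\,\Lambda^{1/2}X_\Theta\big)\,d\nu=0 .
$$

Finally, \eqref{thetabound} gives
$R^2\le2^{4g}\sum_\kappa\Lambda_\kappa\theta(\kappa)^4$. A ball
$\|A\|\le r_0$ is a union of fibres. The integral of $R^2$ over it is
thus at most $2^{4g}$ times the volume of the same ball in the space of
real symmetric matrices. Proposition 1.1 is proved.

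\npa{4.2} Fix a ball $K\subset\CH$. Below, implied constants depend only
on $K$ and $b$. Proposition 1.2 follows from the estimate
\begin{equation}\label{energy}
 \int_{K\cap\{|D|\ge e^{-\ell}\}}\big|\nabla\log|D|\,\big|^2\,dA
 \lesssim\ell,\qquad\ell\ge1,
\end{equation}
since it gives $\int_K|\nabla\chi_\ell|^2\,dA=O(1/\ell)$.

By Sard's theorem and Lemma 2.1, the critical points $p$ of $F_A$ are
nondegenerate for almost every $A$. Each critical value
$\varepsilon=F_A(p)$ is then locally a smooth complex function of $A$,
and
$$
 d\log\varepsilon\,(\delta A)=-\tr(V\delta A),\qquad
 V=M(p)^{-1},\qquad \tr V=F_z(p)/F(p)=0 .
$$
On the domain of \eqref{energy} we have
$e^{-\ell}\lesssim|\varepsilon|\lesssim1$, and so
$\|V\|\lesssim e^{\ell}$. It suffices to bound the integral of
$\sum_p\|V\|^2$. We divide the pairs $(A,p)$ into two classes.

Suppose first that $|\tr V^2|\le\frac12\|V\|^2$. Then the coarea factor
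of the map $\varepsilon$ to $\C=\R^2$ is
$$
 \frac12\,|\varepsilon|^2\big(\|V\|^4-|\tr V^2|^2\big)^{1/2}
 \ge\frac25\,|\varepsilon|^2\,\|V\|^2 .
$$
Within this class, the level sets of $\varepsilon$ are semialgebraic, of
codimension two and of bounded complexity. Their volumes in $K$ are
uniformly bounded by the Cauchy--Crofton formula; see
\cite[Chapter 5]{YC}. By the coarea formula, the class contributes at
most a constant times
$$
 \int_{e^{-\ell}\lesssim|\varepsilon|\lesssim1}
 |\varepsilon|^{-2}\,d^2\varepsilon\lesssim\ell .
$$

Suppose next that $|\tr V^2|>\frac12\|V\|^2$. Since $\tr V=0$, we have
$|\tr(\wedge^2V)|>\frac14\|V\|^2$. So the two largest singular values of
$V$ are both comparable to $\|V\|$. Hence $A\in K_\delta$ for some
$\delta\lesssim\|V\|^{-1}$, where
$$
 K_\delta=\big\{A\in K:\ \|(z-A-xB)|_U\|\le\delta
 \text{ for some }(x,z)\in\C^2\text{ and }U\in\mathrm{Gr}(2,\C^n)\big\}.
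$$
Lemma 4.1 below shows that each dyadic range of $\|V\|\ge1$ contributes
$O(1)$. There are $O(\ell)$ such ranges, and \eqref{energy} follows.

\begin{lem}
The volume of $K_\delta$ is $O(\delta^2)$.
\end{lem}
\prf We may assume $\delta\le1$. Then the relevant $(x,z)$ are bounded,
because the entries of $b$ are distinct. Let $B_U$ be the compression
of $B$ to $U$. Compressing $z-A-xB$ to $U$ and taking the
anti-Hermitian part, we get
\begin{equation}\label{imag}
 \|\im z-(\im x)\,B_U\|\lesssim\delta .
\end{equation}

The traceless part $B_U^0$ is a section of a real bundle of rank three
over the Grassmannian. We claim that it is transversal to the zero
section. Let $B':U\to U^\perp$ be the off-diagonal block of $B$. The
derivative of $B_U$ in a direction $Z:U\to U^\perp$ is
$Z^*B'+(B')^*Z$. If a nonzero traceless Hermitian operator $H$ on $U$ is
orthogonal to all these derivatives, then $B'H=0$. Such an $H$ is
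invertible, so $U$ is invariant under $B$. But then $B_U$ has distinct
eigenvalues, and $B_U^0\ne0$. This proves the claim.

Consequently the set $\{U:\|B_U^0\|\le\epsilon\}$ has measure
$O(\epsilon^3)$. The set of bounded triples $(x,z,U)$ satisfying
\eqref{imag} thus has measure at most a constant times
$$
 \delta\int_{\R}\min\big(1,(\delta/|y|)^3\big)\,dy\lesssim\delta^2 .
$$
The same bound holds for its $\delta$-neighbourhood. The triples form a
manifold of real dimension $4n-4$, so this set is covered by
$O(\delta^{2-(4n-4)})$ balls of radius $\delta$.

For each of these balls, with centre $(x,z,U)$, the restriction $A|_U$
is prescribed up to $O(\delta)$. The linear map $A\mapsto A|_U$ has
real rank $n^2-(n-2)^2=4n-4$, and its singular values do not depend on
$U$. Each ball therefore accounts for a volume $O(\delta^{4n-4})$ in
$K$. Multiplying the two bounds proves the lemma, and with it
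Proposition 1.2. $\Box$

\end{document}
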